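\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
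\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\title{Integral Cyclotomic Structures on Symplectic Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact, symplectically atoroidal manifold with contact boundary. Given an equivariant trivialization of the polarization class, Rezchikov lifted the symplectic cohomology of $M$ to a genuine $p$-cyclotomic spectrum, one prime at a time. We construct a lift which is a genuine $S^1$-spectrum and is cyclotomic at all primes simultaneously. We prove that it is independent of choices, and compute its $S^1$-geometric fixed points when $M$ is stably polarized. With periodic complex cobordism in place of the sphere, we obtain a cyclotomic spectrum with no hypothesis on the polarization class. We also show that the Frobenius of a Weinstein domain need not lift to homotopy fixed points, which answers a question of Rezchikov. The spectra are extracted directly from the space of Floer half-cylinders for all continuation data, without flow categories or equivariant perturbations.
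\end{abstract}

\section{Introduction}

An invariant defined by a generic choice tends to forget the symmetries of the problem it came from. One remedy is to make all choices at once. A regular Floer datum is seldom invariant under rotation of loops, and passing to $k$-fold covers replaces it by a different datum. The space of all Floer data, however, is preserved by both operations. In this paper we extract a Floer homotopy type from this space.

Call a compact symplectic manifold $M^{2n}$ \emph{admissible} if it is symplectically atoroidal and has contact boundary, possibly empty. The Liouville form near the boundary is part of the structure, and Liouville domains are the main examples. The symplectic cohomology $SH^*(M)$ is the colimit of the Floer cohomology groups $HF^*(\tau)$ of Hamiltonians of slope $\tau$. These groups lift to spectra once the polarization class of the free loop space is trivialized \cite{CJS,Large,AB}.

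Rezchikov \cite[Theorem 3]{Rez} showed that a suitably equivariant trivialization gives, for each prime $p$, a lift of $SH^*(M)$ to a genuine $p$-cyclotomic spectrum. He works with the flow categories of the iterates of one nondegenerate Hamiltonian, so only the groups $C_{p^k}$ act. That paper leaves aside the circle action and the compatibility between primes, and only sketches the independence of choices. The $p$-typical structure is still the one used in \cite{Rez2}. C\^ot\'e and Kartal \cite{CK} construct a circle action, but it is of Borel type and its geometric fixed points vanish.

We obtain the whole structure. Our hypothesis is a \emph{cyclotomic trivialization} of the polarization class. This is the version, for the whole circle and for all covers, of the trivializations used in \cite{Rez}; see Definition \ref{def:system} and Example \ref{ex:homotopy}. As in \cite{Rez}, it fixes the gradings and signs in Floer cohomology.

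\begin{theorem}\label{thm:main}
Let $M$ be admissible, with a cyclotomic trivialization. There is a directed system of genuine $S^1$-spectra $CF^\tau$, $\tau>0$, whose colimit $SH^\bullet(M,\bS)$ has the following properties.
\begin{enumerate}[(a)]
\item It is a genuine cyclotomic spectrum in the sense of \cite[Section II.3]{NS}. For every $k\geq1$ the structure map
\[\Phi^{C_k}SH^\bullet(M,\bS)\longrightarrow SH^\bullet(M,\bS)\]
is an equivalence of genuine $S^1$-spectra, and it restricts to equivalences $\Phi^{C_k}CF^\tau\simeq CF^{\tau/k}$.
\item We have $H_*(SH^\bullet(M,\bS);\Z)\cong SH^{-*}(M)$. If $\tau$ is not the period of a Reeb orbit, then $H_*(CF^\tau;\Z)\cong HF^{-*}(\tau)$, and $CF^\tau$ is a finite genuine $C_k$-spectrum for every $k$.
\item Up to equivalence of genuine cyclotomic spectra, it depends only on $M$ and on the homotopy class of the cyclotomic trivialization.
\end{enumerate}
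\end{theorem}

In particular, the integral topological cyclic homology of $SH^\bullet(M,\bS)$ is defined. The basic source of trivializations is a \emph{stable polarization}, that is, a Lagrangian subbundle $\Lambda\subset TM\oplus\C^m$.

\begin{theorem}\label{thm:circle}
A stable polarization $\Lambda$ determines a cyclotomic trivialization, for which
\[\Phi^{S^1}SH^\bullet(M,\bS)\simeq F\big(M^{\R^{n+m}-\Lambda},\bS\big).\]
\end{theorem}

The right side is the dual of a Thom spectrum. For a stable framing it is $F(\Sigma^\infty_+M,\bS)$, as predicted in \cite{Rez}.

For a general $M$, the moduli spaces of Floer theory are stably complex rather than framed, and the natural coefficients are periodic complex cobordism $MUP$ \cite{AB,PoS,BP}. With these coefficients the hypothesis on the polarization class can be dropped.

\begin{theorem}\label{thm:mup}
Let $M$ be any admissible manifold. There is a genuine $S^1$-spectrum $SH^\bullet(M,MUP)=\colim_\tau CF^\tau_{MUP}$ with equivariant maps
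\[SH^\bullet(M,MUP)\longrightarrow\Phi^{C_p}SH^\bullet(M,MUP)\]
for all primes $p$. It is thus a cyclotomic spectrum in the sense of \cite[Definition II.1.1]{NS}. A regular Floer datum of slope $\tau$ gives two filtrations of $CF^\tau_{MUP}$. The first is finite, with one quotient $\Sigma^{-|x|}MUP$ for each periodic orbit $x$. The second has quotients $CF^j\otimes\Sigma^{-j}MU$, $j\in\Z$, where $CF^*$ is the $2$-periodic Floer complex; on lowest homology groups its connecting maps are the Floer differentials, up to sign.
\end{theorem}

\paragraph{Frobenius lifts.} Rezchikov asks whether, for a Weinstein domain, the Frobenius $SH^\bullet\to(SH^\bullet)^{tC_p}$ factors through the homotopy fixed points \cite[Introduction]{Rez}. Such a lift would be a symplectic analog of the map taking a loop to its $p$-fold cover. The answer is negative.

\begin{theorem}\label{thm:frob}
Let $M$ be the Milnor fiber of $z_0^8+z_1^8+z_2^8+z_3^8$, a stably framed Weinstein domain. For every cyclotomic trivialization and every prime $p$, the Frobenius of $SH^\bullet(M,\bS)$ has no lift to the homotopy $C_p$-fixed points, even after $p$-completion.
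\end{theorem}

\begin{remark}
We do not compare our spectra with those obtained from flow categories, and we do not construct an $MUP$-module structure in Theorem \ref{thm:mup}. The proof of Theorem \ref{thm:frob} also applies to the model of \cite{Rez}; see Remark \ref{rk:model}.
\end{remark}

\paragraph{Half-cylinders.} Consider a gradient flow on a manifold $X$, and suppose that the set $W$ of points with bounded backward orbit is closed. The homotopy cofiber of $X\setminus W\to X$ is a form of the Conley index. It is the homology of $X$ with coefficients in the constant sheaf on $W$, and its definition involves no transversality. In Floer theory $W$ becomes the space of half-cylinders of finite energy. This space is singular and infinite-dimensional, but taking half of the Fourier modes of the boundary loop gives a map $\pi:W\to B$ which is \emph{locally proper}. We can therefore form the homology of $B$ with coefficients in $\pi_!\bS$. We include in $B$ the space of all continuation data on the half-cylinder, which makes the circle action and the cyclotomic structure strict. The data which agree with one fixed regular datum near infinity are dense in this space, and this lets us compute the underlying spectrum.

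Floer homotopy types were defined through Conley indices by Manolescu \cite{Man} and Kragh \cite{Kragh}. Compactness relative to a spectral projection is the basis of Lipyanskiy's semi-infinite cycles \cite{Lip}, and half-cylinders with Lagrangian boundary conditions appear in \cite{AS}. We encode cyclotomic structures as Hesselholt and Madsen do \cite{HM}. Circle-equivariant Frobenius maps on complex cobordism itself are studied in \cite{BMY,CL}.

\paragraph{Outline of paper.} Section \ref{sec:proper} associates a genuine equivariant spectrum to a locally proper map. Section \ref{sec:floer} fixes conventions in Floer theory, and Section \ref{sec:index} expresses trivializations as boundary conditions. Section \ref{sec:half} studies the space of half-cylinders. The theorems are proved in Section \ref{sec:homotopy}. From Floer theory we use only the classical facts on compactness, exponential decay, transversality and coherent orientations \cite{Sal,FH,Abo}.

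\section{Locally Proper Maps: Definitions and Constructions}\label{sec:proper}

\subsection{The spectrum of a locally proper map}

Let $G\subset S^1$ be a closed subgroup, and let $\pi:W\to B$ be a map of metrizable $G$-spaces. We call $\pi$ \emph{locally proper} if each point of $W$ has a closed neighborhood on which $\pi$ is proper, meaning that preimages of compact sets are compact. This property passes to locally closed subsets and to base changes. If $B$ is compact, it says that $W$ is locally compact.

Let $\cC$ be the algebra of bounded continuous functions $f:W\to\R$ such that $\pi$ is proper on the support of $f$, and $g\mapsto f\circ g$ is continuous on $G$ in the supremum norm. Convolving bump functions over $G$ shows that $\cC$ separates points and has no common zero. Let $V$ be a finite-dimensional inner product space. We view an element $f$ of the normed space $(\cC\oplus\R)\otimes V$ as a function $W\to V$ together with a value at infinity $f(\infty)\in V$. Put
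\[E(V)=B\times\{f: f(\infty)\neq0\},\qquad E_0(V)=\{(b,f)\in E(V): f\text{ has no zero on }\pi^{-1}(b)\}.\]
The subset $E_0(V)$ is open, because supports are proper.

For an open subset $E_0\subset E$, let $\Cone(E,E_0)$ be the subspace $E\times\{0\}\cup E_0\times[0,\infty)$ of $E\times[0,\infty)_t$, with an added basepoint whose basic neighborhoods are given by $t>T$. The open cover by $\{t<2\}$ and $\{t>1\}\cup\{*\}$ shows that this is a homotopy cofiber of $E_0\to E$. The construction commutes with fixed points.

\begin{definition}
The orthogonal $G$-spectrum $\Gamma(W/B)$ has spaces $\Cone(E(V),E_0(V))$ and structure maps
\[(b,f,t)\wedge v\longmapsto(b,(f,v),t+|v|^2),\qquad v\in V'.\]
Given a map $B'\to B$, define $\Gamma(W/B)|_{B'}$ in the same way, with the same functions $f$ but with $b\in B'$.
\end{definition}

Extension by zero makes $\Gamma(W/B)$ covariant for open inclusions in $W$. Pullback of functions makes it contravariant for proper maps over $B$.

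For a locally compact Hausdorff space $X$, let $D_c(X)$ be the spectrum of compactly supported sections of the constant sheaf $\bS$. On compact spaces this is \v{C}ech stable cohomotopy: it equals $F(X_+,\bS)$ on finite complexes, and it takes cofiltered limits to colimits. For $O\subset X$ open there is a cofiber sequence $D_c(O)\to D_c(X)\to D_c(X\setminus O)$, and $O\mapsto D_c(O)$ is a cosheaf \cite[Section 5.5.5]{HA}.

\begin{proposition}\label{prop:formula}
For a simplex $\sigma:\Delta^j\to B'$, let $W_\sigma=W\times_B\Delta^j$. There is a natural equivalence of underlying spectra
\[\Gamma(W/B)|_{B'}\simeq\hocolim_{[j]\in\Delta^{op}}\ \bigvee_{\sigma:\Delta^j\to B'}D_c(W_\sigma).\]
In particular $\Gamma(W/B)|_{B'}\to\Gamma(W'/B')$ is an equivalence for $W'=W\times_BB'$, so there are base change maps $\Gamma(W'/B')\to\Gamma(W/B)$.
\end{proposition}

\begin{proof}
For a space $X$ over $B'$, let $\Lift_\sigma X$ be the space of lifts of $\sigma$. The evaluation map from the homotopy colimit of $[j]\mapsto\coprod_\sigma\Lift_\sigma X$ to $X$ is a weak equivalence \cite{Dress}. To see this, pass to singular complexes. In singular degree $l$ we get the singular complex of the space of maps $\Delta^l\to X$ with image in a fiber, and this space deformation retracts to $X$. It therefore suffices to identify the spectrum $V\mapsto\Cone(\Lift_\sigma E(V),\Lift_\sigma E_0(V))$ with $D_c(W_\sigma)$.

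Let $W_\sigma^+=W_\sigma\cup\Delta^j$ be the fiberwise one-point compactification. The linear map
\[C(\Delta^j,(\cC\oplus\R)\otimes V)\longrightarrow C(W_\sigma^+,V)\]
has dense image by the Stone--Weierstrass theorem. Under a continuous linear map of normed spaces with dense image, the preimage of an open set is weakly equivalent to that set \cite{Pal}. Hence
\begin{equation}\label{eq:lifts}
\Lift_\sigma E_0(V)\simeq C(W^+_\sigma,V\setminus0),\qquad \Lift_\sigma E(V)\simeq\{g\in C(W^+_\sigma,V): 0\notin g(\Delta^j)\}\simeq C(\Delta^j,V\setminus 0).
\end{equation}
For compact $X$, put $D'(X)(V)=\Cone(C(X,V),C(X,V\setminus0))$. By \eqref{eq:lifts} and the sequence of a triple, our spectrum is the fiber of $D'(W_\sigma^+)\to D'(\Delta^j)$. Evaluation gives a natural map $D'(X)\to D_c(X)$. For a finite complex it is given in level $i$ by the map $\Sigma C(X,S^{i-1})\to C(X,S^i)$, so it is a stable equivalence by the Freudenthal theorem. Both sides take cofiltered limits to colimits, so it is an equivalence for all compact $X$.
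\end{proof}

\subsection{Geometric fixed points}

For a closed subgroup $K\subset G$ we use the model
\[(\Phi^KX)(\R^i)=\hocolim_{V:\,V^K=0}X(\R^i\oplus V)^K\]
of \cite[Section II.2]{NS}, where $V$ runs over the finite-dimensional subrepresentations of a complete universe. Restricting equivariant functions to fixed points gives maps
\begin{equation}\label{eq:r}
r_K:\Gamma(W/B)(V)^K\longrightarrow\Gamma(W^K/B^K)(V^K).
\end{equation}
These commute with the structure maps, and $r_L=r_{L/K}\circ r_K$ for $K\subset L$.

\begin{proposition}\label{prop:fixed}
The map $\Phi^K\Gamma(W/B)\to\Gamma(W^K/B^K)$ is an equivalence of genuine $G/K$-spectra. The same holds after restriction along a $G$-map $B'\to B$.
\end{proposition}

\begin{proof}
Geometric fixed points detect equivalences, so by transitivity it suffices to treat underlying spectra. We apply the proof of Proposition \ref{prop:formula} to $K$-fixed points; by averaging, \eqref{eq:lifts} holds for equivariant functions. It remains to show that, for a compact Hausdorff $K$-space $X$, the restriction map
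\[\hocolim_{V^K=0}C\big(X,(\R^i\oplus V)\setminus0\big)^K\longrightarrow C(X^K,\R^i\setminus0)\]
is a weak equivalence.

A lifting problem over a disk $A$ is a nowhere zero equivariant map $g:X\times\partial A\cup X^K\times A\to\R^i\oplus V$. Extend $g$ equivariantly to $X\times A$. Its zeros project to a compact subset of $X\setminus X^K$. By the Peter--Weyl theorem there is an equivariant map $g':X\to V'$, with $(V')^K=0$, which has no zero on this subset. Then $(g,g')$ solves the problem, after the homotopy $(g,\lambda g')$ on $X\times\partial A$. This homotopy is constant on fixed points.
\end{proof}

\subsection{Formal properties and Fredholm families}

\begin{lemma}\label{lem:formal}
Let $V$ be a finite-dimensional vector space.
\begin{enumerate}[(a)]
\item For $O\subset W$ open, $\Gamma(O/B)\to\Gamma(W/B)\to\Gamma((W\setminus O)/B)$ is a cofiber sequence. The functor $O\mapsto\Gamma(O/B)$ is a cosheaf.
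\item If $B_1\subset B_2\subset\cdots\subset B$ and every compact subset lies in some $B_i$, then $\Gamma(W/B)\simeq\colim_i\Gamma(W/B)|_{B_i}$.
\item The spectrum $\Gamma(W/B)$ is unchanged by restriction to an open subset of $B$ containing $\pi(W)$. If $B=B_0\times[0,\infty]$, it is unchanged by restriction to $B_0\times[0,\infty)$.
\item We have $\Gamma(W\times Q/B\times Q)\simeq\Gamma(W/B)\wedge Q_+$, as well as
\[\Gamma(W\times0/B\times V)\simeq\Sigma^V\Gamma(W/B),\qquad \Gamma(W\times V/B)\simeq\Sigma^{-V}\Gamma(W/B).\]
\item For $O\subset B\times V$ open, $\Gamma(O/B)\simeq\Sigma^{-V}\Sigma^\infty_+O$, naturally in $O$ and in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b), and the first and last formulas in (d), follow from Proposition \ref{prop:formula}. The first claim in (c) is excision, since $E(V)\setminus E_0(V)$ is closed and lies over $\pi(W)$. The second holds because $E(V)$ and $E_0(V)$ are open in a product with $[0,\infty]$, so compact families in them can be pushed away from $\infty$. The middle formula in (d) follows from the first, (a) and (c).

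Both sides of (e) are cosheaves on $B\times V$. By (c) and (d) they agree naturally on products of an open set with a convex open set. These products form a basis closed under finite intersections, so the cosheaves agree.
\end{proof}

By Proposition \ref{prop:fixed}, base change, the cofiber sequence in (a), parts (b) and (c), and the first two formulas in (d) also hold for genuine $G$-spectra.

Let $Q$ be a metrizable space with a basis of contractible open sets, and let $B\to Q$ be a Hilbert bundle. We call $\pi:W\to B$ a \emph{Fredholm family over $Q$} if two conditions hold. First, $W$ is locally the product of an open subset of $Q$ and a Hilbert manifold, and both $\pi$ and the transition maps have continuous derivatives along the fibers over $Q$. Second, the fiberwise derivative $d\pi$ is Fredholm.

\begin{lemma}\label{lem:thom}
For a Fredholm family, $\Gamma(W/B)$ is the Thom spectrum of a stable spherical fibration on $W$, naturally for open inclusions and for base change in $Q$. Over each compact subset this is the fibration of the virtual bundle $-\ind d\pi$.
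\end{lemma}

\begin{proof}
By the inverse function theorem with parameters, we may write locally $W=U\times\R^a$ and $\pi(q,v)=(q,\psi(q,v))$, where $U\times\R^b$ is open in $B$. Then $W$ is a closed graph in $(U\times\R^b)\times\R^a$, and this ambient space is homeomorphic to $W\times\R^b$. Lemma \ref{lem:formal}(a),(e) give $\Gamma(O/B)\simeq\Sigma^{b-a}\Sigma^\infty_+O$, naturally for open subsets $O$ of the chart and for base change.

Consider the poset of contractible open sets contained in charts. By \cite[Theorem A.3.1]{HA}, every open subset of $W$ is the homotopy colimit of the members of this poset which it contains. Together with the cosheaf property, this shows that $\Gamma(W/B)$ is the colimit of the spectra $\Gamma(O/B)$ over this poset. That is a diagram of spheres and equivalences, indexed by a poset whose nerve is weakly equivalent to $W$. Its colimit is a Thom spectrum over $W$.

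On a neighborhood $O$ of a compact set, choose a fiberwise $C^1$ map $g:O\to\R^a$ such that $(\pi,g)$ is a locally closed embedding with injective derivative. Let $\nu$ be a complement to the image of the derivative, so that $\nu-\R^a=-\ind d\pi$. The map $(w,v)\mapsto(\pi,g)(w)+v$ sends the small nonzero vectors of $\nu$ into the complement of $O$. By Lemma \ref{lem:formal}(a),(e) it induces a map $\Sigma^{-a}O^\nu\to\Gamma(O/B)$, which is locally an equivalence. This identifies the fibration.
\end{proof}

We use two consequences. First, a base change or open inclusion which is a weak equivalence on $W$ induces an equivalence on $\Gamma$. Second, if the index is a constant $j$, then $H_{-j}\Gamma(W/B)=H_0(W;o)$, where $o$ is the orientation system of $\det d\pi$. If $d\pi$ is onto at $w$ and $A$ is a small oriented open disk around $w$ in its fiber, then the generator of $H^j_c(A)=H_{-j}\Gamma(A/\mathrm{pt})$ maps to the class of $w$ with that orientation.

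\section{Review of Hamiltonian Floer Homology}\label{sec:floer}

Let $M^\circ$ be the interior of $M$, and let $LM$ be the space of smooth loops in $M^\circ$. Fix a Riemannian metric which is a product near $\partial M$. Fix also a collar on which the Liouville form is $r\alpha$, with $\alpha$ the contact form and $r\leq1$.

A \emph{Floer datum} $\fd=(H,J)$ of slope $\tau>0$ consists of a Hamiltonian and a compatible almost complex structure, both depending on $t\in S^1=\R/\Z$. On the collar we require that $H=\tau r$, and that $J$ preserves the contact distribution and takes $r\partial_r$ to the Reeb field. If $\partial M$ is empty, all conditions on slopes are omitted. The Cayley transform $J\mapsto(J+J_0)^{-1}(J-J_0)$, with $J_0$ a fixed $t$-independent structure of this type, makes the Floer data into a convex set.

We use the conventions of \cite{Abo}. Thus $i_{X_H}\omega=-dH$, Floer's equation is
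\begin{equation}\label{eq:floer}
\partial_su+J(\partial_tu-X_H)=0,
\end{equation}
and differentials and continuation maps have their output at $s=-\infty$. The action is $\mathcal A_H(\gamma)=-a(\gamma)+\int H(\gamma)\,dt$. Here $a(\gamma)$ is the area of a cylinder from a base loop in the same component to $\gamma$; it is well defined because $M$ is atoroidal. A datum is \emph{nondegenerate} if its slope is not a Reeb period and its $1$-periodic orbits are nondegenerate. It is \emph{regular} if, in addition, the linearized operator $D_v$ is onto for every Floer trajectory $v$.

\begin{definition}
A \emph{path} $\fp=(R,(H_s,J_s)_{s\leq0})$ consists of a number $R$ and a smooth family of Floer data. We require that the family is constant for $s\ll0$, that its slope $\tau(s)$ is nonincreasing in $s$, and that
\begin{equation}\label{eq:R}
\sup\big(|H|+|d_MH|\big)+\int_{-\infty}^0\max|\partial_sH_s|\,ds\leq R.
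\end{equation}
Let $\cP$ be the convex set of paths, with the topology of convergence of $R$ and $C^\infty_{loc}$ convergence of $(H,J)$. Let $\cP^\tau$ be the subset on which all slopes are at most $\tau$.
\end{definition}

Since $R$ bounds the slope, each compact subset of $\cP$ lies in some $\cP^\tau$. The circle acts on $\cP$ by rotation. The \emph{$k$-fold cover}
\begin{equation}\label{eq:cover}
(R,H_{s,t},J_{s,t})\longmapsto(kR,\,kH_{ks,kt},\,J_{ks,kt})
\end{equation}
is a homeomorphism $\cP\to\cP^{C_k}$, and it takes $\cP^{\tau/k}$ onto $(\cP^\tau)^{C_k}$.

Put $Z=(-\infty,0]\times S^1$, and write $L^2_j$ for Sobolev spaces. Let $\cS$ be the space of pairs $(\fp,u)$, where $u:Z\to M$ is a finite-energy solution of \eqref{eq:floer} for $\fp$, of class $L^2_{2,loc}$, whose boundary loop $u(0)$ lies in $M^\circ$. We use the $L^2_{2,loc}$ topology on $u$. On the collar we have $\Delta(r\circ u)=|\partial_su|^2-\tau'(s)\,r\circ u\geq0$, so $u$ avoids $\partial M$ by the strong maximum principle. The cover $u\mapsto u(ks,kt)$ identifies $\cS$ with $\cS^{C_k}$.

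\begin{lemma}\label{lem:energy}
Let $(\fp_i,u_i)\in\cS$, with $\fp_i$ convergent in $\cP$ and the loops $u_i(0)$ of bounded length. Then a subsequence of the $u_i$ converges in $C^\infty_{loc}$ on $\{s<0\}$ to a solution of finite energy.
\end{lemma}

\begin{proof}
The energy of $u_i$ on $[s,0]\times S^1$ is $\mathcal A_{H_s}(u_i(s))-\mathcal A_{H_0}(u_i(0))+\iint\partial_sH$. Since $u_i$ has finite energy and $\fp_i$ is eventually constant, there are arbitrarily negative $s$ for which $u_i(s)$ has length at most $R_i+1$. By the Arzel\`a--Ascoli theorem, $a$ is bounded on loops of bounded length. So \eqref{eq:R} bounds the energies uniformly. An atoroidal manifold contains no nonconstant holomorphic spheres, and Floer compactness applies. (We may assume that $|X_H|\leq|d_MH|$ for the fixed metric; otherwise the length bound changes by a constant factor.)
\end{proof}

\section{Index theory}\label{sec:index}

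For $\gamma\in LM$, put $\cH_\gamma=L^2_{3/2}(\gamma^*TM)$. Let $J$ be a compatible complex structure on $\gamma^*TM$ of class $L^2_{3/2}$. In a complex trivialization of this class, let $\Pi_J$ be the projection onto the nonnegative Fourier modes, and let $\cH^J_\gamma$ be its image. The Hilbert transform $\mathsf H$ commutes with $L^2_{3/2}$ matrix functions modulo compact operators, as one sees by approximating them by trigonometric polynomials. Hence $\Pi_J=\frac12(1+J\mathsf H)$ modulo compact operators, independently of the trivialization.

For two such structures, $\Pi_{J'}$ agrees on $\cH^J_\gamma$ with $\frac12(1-J'J)$ modulo compact operators. This is an invertible bundle map intertwining $J$ and $J'$. Therefore
\begin{equation}\label{eq:hardy}
\Pi_{J'}:\cH^J_\gamma\to\cH^{J'}_\gamma\ \text{ is Fredholm.}
\end{equation}
Given Hilbert spaces $\cK$ and $\cE$, call a bounded operator $\beta:\cH_\gamma\oplus\cK\to\cE$ \emph{elliptic} if it is Fredholm on $\cH^J_\gamma\oplus\cK$ for every $J$.

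\begin{definition}\label{def:system}
A \emph{boundary system} consists of
\begin{itemize}
\item a metrizable $S^1$-space $Y$ with a basis of contractible open sets;
\item an equivariant map $Y\to LM$, $y\mapsto\gamma_y$, which is a Serre fibration;
\item equivariant Hilbert bundles $\cK,\cE$ over $Y$, and an equivariant family of elliptic operators $\beta_y:\cH_{\gamma_y}\oplus\cK_y\to\cE_y$.
\end{itemize}
Transition functions and $\beta$ are norm continuous, and the circle acts continuously on total spaces. The system is a \emph{trivialization} if the fibers $Y_\gamma$ are weakly contractible.

The system is \emph{cyclotomic} if each $k$-fold cover $LM\to LM^{C_k}$ is lifted to a homeomorphism $Y\to Y^{C_k}$ and to bundle isomorphisms $\cK\to\cK^{C_k}$ and $\cE\to\cE^{C_k}$. These lifts must intertwine $\beta$ and the actions of $S^1\cong S^1/C_k$, and the lifts for $k$ and $l$ must compose to the lift for $kl$.
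\end{definition}

\begin{example}[Stable polarizations]\label{ex:pol}
Given $\Lambda\subset TM\oplus\C^m$, let $Y=LM$. Let $\cK$ be the sum of $\R^{n+m}$ and the span of the strictly positive modes in $L^2_{3/2}(S^1,\C^m)$. Put
\[\cE_\gamma=L^2_{3/2}\big(\gamma^*((TM\oplus\C^m)/\Lambda)\big),\qquad\beta(\eta,e,\kappa)=(\eta,\kappa)\bmod\Lambda.\]
Ellipticity is the Fredholm property of the Riemann--Hilbert problem with a Lagrangian boundary condition. Pullback along covers makes this a cyclotomic trivialization. The summand $\R^{n+m}$ only normalizes the grading.
\end{example}

\begin{example}[Null-homotopies of the polarization class]\label{ex:homotopy}
Let $\nabla$ be a connection which is unitary for $J_0$. The polarization class is represented by the operators $J_0\nabla_t:L^2_1(\gamma^*TM)\to L^2(\gamma^*TM)$. In \cite{Rez} it is trivialized by a homotopy $A_\gamma(s)$, $s\geq0$, through self-adjoint Fredholm operators to an invertible family. We take the homotopy to be constant for $s\leq1$ and for $s\gg0$. Suppose that it is $S^1$-equivariant and compatible with covers: on the $k$-fold cover of $\gamma$, it acts on $C_k$-invariant sections as $kA_\gamma(s)$. Put $Y=LM\times(0,\infty)$ and
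\begin{gather*}
\cK=L^2(\R_+,L^2_1)\cap L^2_1(\R_+,L^2),\qquad\cE=L^2(\R_+,L^2)\oplus L^2_{1/2},\\
\beta_{\gamma,c}(\eta,\xi)=\big(c^{-1}(\partial_s+A_\gamma(cs))\xi,\ \xi(0)-\eta-c^{-1}\nabla_t\eta\big).
\end{gather*}
The operator $\partial_s+A_\gamma(cs)$ is Fredholm with the Atiyah--Patodi--Singer condition prescribing $(1-\Pi_{J_0})\xi(0)$, and $\xi\mapsto\Pi_{J_0}\xi(0)$ is compact on its kernel. The isomorphism $1+c^{-1}\nabla_t$ commutes with $\Pi_{J_0}$ modulo compact operators. So $\beta$ is elliptic by \eqref{eq:hardy}. The maps $c\mapsto kc$ and $\xi\mapsto\xi(ks,kt)$ make this a cyclotomic trivialization.
\end{example}

\begin{example}[The restricted Grassmannian]\label{ex:gr}
For any $M$, let $Y_U$ be the space of pairs $(\gamma,P)$, where $P$ is a $J_0$-linear, $L^2$-orthogonal projection on sections of $\gamma^*TM$ which differs from $\Pi_{J_0}$ by a smoothing operator. Here $\Pi_{J_0}$ is formed in a smooth unitary trivialization, and we use the $C^\infty$ topology on integral kernels. Take $\cK=0$, $\cE=P\cH_\gamma$ and $\beta=P$. This is elliptic by \eqref{eq:hardy}. The map $Y_U\to LM$ is a fiber bundle. Its fiber is the smooth restricted Grassmannian, and the index bundle of $P:\cH^{J_0}_\gamma\to P\cH_\gamma$ classifies an equivalence from this fiber to $\Z\times BU$ \cite[Chapters 6 and 7]{PS}.
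\end{example}

\section{The space of half-cylinders}\label{sec:half}

Choose $\epsilon>0$ smaller than the convexity radius. After shrinking $\epsilon$, choose a smooth family of Darboux charts $\ell(q,\cdot)$, each from the $\epsilon$-ball around $q$ to $T_qM$, taking $q$ to $0$ with derivative the identity. Given a boundary system, define
\begin{gather*}
W=\big\{(y,\kappa,\fp,u):\ \kappa\in\cK_y,\ (\fp,u)\in\cS,\ \max_t\operatorname{dist}(\gamma_y(t),u(0,t))<\epsilon\big\},\\
B=\cE\times\cP,\qquad\pi(y,\kappa,\fp,u)=\big(\beta_y(\ell(\gamma_y,u(0)),\kappa),\ \fp\big).
\end{gather*}
This is a map of metrizable $S^1$-spaces. The derivative of $\ell$ is symplectic, so it carries the complex structure along $u(0)$ to a compatible structure $J$ on $\gamma_y^*TM$. We use this identification without further mention.

\begin{proposition}\label{prop:locprop}
The map $\pi$ is locally proper.
\end{proposition}

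\begin{proof}
Fix $w_0=(y_0,\kappa_0,\fp_0,u_0)$, and put $Z'=[-2,0]\times S^1$ and $Z''=[-2,-1]\times S^1$. Write maps near $u_0|_{Z'}$ as $u=\exp_{u_0}\xi$, and trivialize the bundles near $w_0$. Let $\bar\partial_\fp u$ denote the left side of \eqref{eq:floer}, and consider
\[\Psi_{y,\fp}(\xi,\kappa)=\big(\bar\partial_\fp u,\ \beta_y(\ell(\gamma_y,u(0)),\kappa),\ \xi|_{Z''}\big)\in L^2_1(Z')\oplus\cE_{y_0}\oplus L^2_2(Z'').\]
In a complex trivialization of $u_0^*TM$, the derivative of the first component at $w_0$ is $\bar\partial=\partial_s+i\partial_t$ plus a compact operator. Fourier expansion gives
\[\|(1-\Pi_J)\xi(0)\|\leq C\big(\|\bar\partial\xi\|+\|\xi|_{Z''}\|\big),\qquad
\|\xi\|_{L^2_2(Z')}\leq C\big(\|\bar\partial\xi\|+\|\xi|_{Z''}\|+\|\Pi_J\xi(0)\|\big).\]
Since $\beta$ is elliptic, it follows that the derivative of $\Psi$ at $w_0$ has closed range and finite-dimensional kernel. Let $\mathrm{pr}$ be a projection onto that kernel. By continuity of the derivative, for $(y,\fp)$ near $(y_0,\fp_0)$ and $z,z'$ in a small closed ball around $(0,\kappa_0)$, we have
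\begin{equation}\label{eq:est}
\|z-z'\|\leq C\|\Psi_{y,\fp}(z)-\Psi_{y,\fp}(z')\|+C\|\mathrm{pr}(z-z')\|.
\end{equation}

These conditions define a closed neighborhood $N$ of $w_0$. We take it small enough that the open conditions on $u(0)$ hold throughout the ball. Suppose that $w_i\in N$ and that $\pi(w_i)$ converges, with $(y_i,\fp_i)\to(y,\fp)$. By Lemma \ref{lem:energy} we may assume that the $u_i$ converge on $\{s<0\}$ to a finite-energy solution. We may also assume that $\mathrm{pr}(z_i)$ converges. Then $\Psi_{y_i,\fp_i}(z_i)$ converges. So does $\Psi_{y,\fp}(z_i)$, because $\Psi_{y_i,\fp_i}\to\Psi_{y,\fp}$ uniformly on the ball. By \eqref{eq:est} the sequence $z_i$ is Cauchy, and $w_i$ converges in $N$.
\end{proof}

\begin{remark}\label{rk:nonlinear}
The same proof applies to a family of nonlinear $C^1$ maps in place of $\beta$, near any point at which their derivatives are Fredholm on $\cH^J\oplus\cK$. This is an open condition.
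\end{remark}

For a map $Q\to\cP$, write $W_Q\to B_Q$ for the base change. Let $\fd$ be nondegenerate. We regard it as a constant path, with any sufficiently large $R$. Let $\cP_T$ be the convex set of paths which equal $\fd$ for $s\leq-T$. Every half-cylinder over $\cP_T$ converges at $-\infty$ to an orbit $x$ of $\fd$. We write $\cS_Q(x)$ and $W_Q(x)$ for the resulting strata.

\begin{lemma}\label{lem:strata}
Let $Q=\{\fd\}$ or $Q=\cP_T$. Number the orbits $x_1,\dots,x_N$ in order of nondecreasing action.
\begin{enumerate}[(a)]
\item The sets $\bigcup_{i\leq j}W_Q(x_i)$ are closed.
\item Each $W_Q(x)\to B_Q$ is a Fredholm family over $Y\times Q$.
\item The map $Y_x\to W_Q(x)$, $y\mapsto(y,0,\fd,x)$, is a weak equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $u_i\to u$, where the $u_i$ are asymptotic to $x'$ and $u$ is asymptotic to $x$. Fatou's lemma for the energy on $\{s\leq-T\}$ gives $\mathcal A(x)\leq\mathcal A(x')$. If equality holds, no energy escapes to $-\infty$. Then $x=x'$, and uniform exponential decay gives convergence in $L^2_2(Z)$. This proves (a), and shows that $\cS_Q(x)$ carries the $L^2_2(Z)$ topology.

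The linearized operator $D_u:L^2_2(Z)\to L^2_1(Z)$ is Fredholm when supplemented by $\xi\mapsto\Pi_J\xi(0)$. With no boundary condition it is onto: an element of the cokernel extends by zero to a solution of the adjoint equation on a longer cylinder, and vanishes by unique continuation. So $\cS_Q(x)$ is a family of Hilbert manifolds over $Q$, with tangent spaces $\ker D_u$. On this kernel, $\xi\mapsto\Pi_J\xi(0)\in\cH^J$ is Fredholm and $\xi\mapsto(1-\Pi_J)\xi(0)$ is compact. Ellipticity now gives (b).

Replacing $s$ by $s-\rho$ in both $\fp$ and $u$, for $\rho\in[0,\infty]$, deforms $\cS_Q(x)$ to the constant solution $x$ over $\fd$, with $R$ ranging over an interval. So $\cS_Q(x)$ is contractible. Let $N_\epsilon\subset LM\times\cS_Q(x)$ be the open set where $\gamma$ is $\epsilon$-close to $u(0)$. Its projection to $\cS_Q(x)$ is a microfibration, with fibers contractible by geodesic convexity. Such a map is a weak equivalence \cite[Lemma 2.2]{Wei}, so $N_\epsilon$ is weakly contractible. Finally, $W_Q(x)$ is a Hilbert bundle over the pullback of the fibration $Y\to LM$ to $N_\epsilon$. This proves (c).
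\end{proof}

\section{Floer Homotopy and its Properties}\label{sec:homotopy}

Fix a boundary system. For $Q\to\cP$, put $X(Q)=\Gamma(W/B)|_{B_Q}$. For a cyclotomic trivialization we define
\[SH^\bullet(M,\bS)=X(\cP)=\Gamma(W/B),\qquad CF^\tau=X(\cP^\tau).\]
For the system $Y_U$, the same formulas define $SH^\bullet(M,MUP)$ and $CF^\tau_{MUP}$. By Lemma \ref{lem:formal}(b), $X(\cP)\simeq\colim_\tau X(\cP^\tau)$ as genuine $S^1$-spectra.

\subsection{Reduction to a single Floer datum}

\begin{proposition}\label{prop:single}
If $\fd$ is nondegenerate of slope $\tau$, then $X(\{\fd\})\to X(\cP^\tau)$ is an equivalence of underlying spectra.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:thom} and \ref{lem:strata}, the map $X(\{\fd\})\to X(\cP_T)$ is an equivalence on each stratum. By Lemma \ref{lem:formal}(a) it is an equivalence.

Let $\chi$ be a smooth nonincreasing function, equal to $1$ for $s\leq-1$ and to $0$ for $s\geq0$. Let $c$ be the supremum of $|H|+|d_MH|$ for $\fd$. Define $\Theta:\cP^\tau\times[0,\infty]\to\cP^\tau$ by
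\[\Theta\big((R,\fd_s),T\big)=\Big(3R+2c,\ (1-\chi(s+T))\,\fd_s+\chi(s+T)\,\fd\Big).\]
The new slope is nonincreasing and at most $\tau$, and \eqref{eq:R} holds. The map $\Theta$ is continuous at $T=\infty$, because $\cP$ has the $C^\infty_{loc}$ topology. It sends $\cP^\tau\times[0,T]$ into $\cP_{T+1}$.

The map $\Theta(\cdot,\infty)$ changes only $R$, and so does its linear homotopy to the identity. Since the equation does not involve $R$, the pullback of $W$ along this homotopy is a product. By Lemma \ref{lem:formal}(d), $\Theta(\cdot,\infty)$ therefore identifies $X(\cP^\tau\times\{\infty\})$ with $X(\cP^\tau)$. Using Lemma \ref{lem:formal}(b),(c), we obtain
\[\pi_*X(\cP^\tau)\to\pi_*X(\cP^\tau\times[0,\infty])\cong\colim_T\pi_*X(\cP^\tau\times[0,T])\to\colim_T\pi_*X(\cP_T).\]
Use this as the middle map of the sequence
\[\pi_*X(\{\fd\})\to\pi_*X(\cP^\tau)\to\colim_T\pi_*X(\cP_T)\to\pi_*X(\cP^\tau).\]
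The last two maps compose to the identity. Since $\Theta(\fd,T)$ does not depend on $T$, the first two compose to the isomorphism of the first paragraph. Hence all three maps are isomorphisms.
\end{proof}

\subsection{Comparison with Floer Homology}

Suppose that the components of the fibers of $Y\to LM$ are simply connected. This holds for trivializations and for $Y_U$. Let $\fd$ be regular. A \emph{generator} $\bx$ is a component of a stratum $W_{\{\fd\}}(x)$, or equivalently an orbit $x$ together with a component of $Y_x$. Let $|\bx|$ be the index of $d\pi$ on $\bx$, and let $o_\bx\cong\Z$ be the group of sections of the orientation system of $\det d\pi$.

A cylinder $v$ with limits $x'$ at $-\infty$ and $x$ at $+\infty$ transports $\bx$ to a generator $\bx'$ over $x'$. Linear gluing \cite{FH} gives $|\bx'|=|\bx|+\ind D_v$ and an isomorphism
\begin{equation}\label{eq:glue}
o(D_v)\otimes o_\bx\cong o_{\bx'}.
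\end{equation}
This defines the grading and signs of the Floer complex $CF^j=\bigoplus_{|\bx|=j}o_\bx$, and the signs of continuation maps. For Example \ref{ex:homotopy} it amounts to capping orbits by the given null-homotopy, as in \cite[Section 6.1]{Rez}. For a stable framing it gives the usual complex. For $Y_U$ the index bundles on the fibers are complex, and we get the usual $\Z/2$-graded complex, made $2$-periodic.

Let $W^j\subset W_{\{\fd\}}$ be the union of the generators of degree $j$. When a sequence converges to a point of another stratum, a broken trajectory escapes to $-\infty$, and it has positive index by regularity. So each $\bigcup_{i\leq j}W^i$ is closed, and the generators of degree $j$ are open and closed in $W^j$. We get a filtration of $X(\{\fd\})$ with quotients $\mathrm{gr}^j=\Gamma(W^j/B_{\{\fd\}})$, and $H_{-j}(\mathrm{gr}^j)=CF^j$ by Lemma \ref{lem:thom}.

\begin{proposition}\label{prop:compare}
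Up to signs depending only on $j$, the following hold.
\begin{enumerate}[(a)]
\item The connecting map $\mathrm{gr}^j\to\Sigma\,\mathrm{gr}^{j+1}$ induces the Floer differential on $H_{-j}$.
\item For a trivialization, $H_{-j}X(\cP^\tau)\cong HF^j(\tau)$ whenever $\tau$ is not a Reeb period. The inclusions $\cP^\tau\subset\cP^{\tau'}$ induce the continuation maps.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Changing the boundary condition.} Fix a generator $\bx$ and a point $y\in Y_x$ in its component. Adding a trivial summand to $\cK$ or $\cE$ shifts all the spectra, by Lemma \ref{lem:formal}(d), and introduces only signs which depend on degrees. So we may assume that $|\bx|=0$.

Use $\ell(x,\cdot)$ as coordinates near $x$, and put $Z_+=[0,\infty)\times S^1$. Split $\cH_x=\cH'\oplus\cH''$ into the boundary values of the decaying solutions of the linearized equation on $Z$ and on $Z_+$. By the inverse function theorem, the boundary values of the $L^2_2$-small solutions of \eqref{eq:floer} on $Z_+$ form the graph of a map $\phi$ from a neighborhood of $0\in\cH''$ to $\cH'$, with $\phi(0)=0$ and $d\phi(0)=0$. The restriction of $\beta_y$ to $\cH'\oplus\cK_y$ has index zero, so it differs from an isomorphism $L$ by an operator of finite rank. Put
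\[\beta^1(\eta'+\eta'',\kappa)=L(\eta'-\phi(\eta''),\kappa),\qquad\beta^\lambda=(1-\lambda)\beta_y+\lambda\beta^1.\]

On $\cH'\oplus\cK_y$, the derivatives of the $\beta^\lambda$ at $0$ agree up to finite rank. By Remark \ref{rk:nonlinear} they define a locally proper family of maps $\pi^\lambda:O\to\cE_y$, where $O$ is a neighborhood of the constant solution $x$ in the part of $W_{\{\fd\}}$ over $y$. On each stratum this is a Fredholm family over $[0,1]_\lambda$. By Lemma \ref{lem:thom}, $\pi^0=\pi$ and $\pi^1$ give equivalent filtered spectra. Hence we may compute with $\pi^1$.

A zero of $\pi^1$ has $\kappa=0$, and its half-cylinder $u$ extends by a small solution on $Z_+$ to a trajectory $v$ ending at $x$. Conversely, let $v$ end at $x$, and put $v_\rho(s,t)=v(s+\rho,t)$ for $s\leq0$. Then $v_\rho$ is a zero of $\pi^1$ for all large $\rho$, and $v_\rho\to x$. At this zero, restriction identifies $\ker D_v$ with $\ker d\pi^1$. The indices agree, so $d\pi^1$ is onto. Trivialize $o_\bx$ by the invertible operator $L$. Then this identification of kernels is the gluing isomorphism \eqref{eq:glue} for the boundary condition $\beta^1$, and linear gluing commutes with the homotopy $\beta^\lambda$.

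\emph{Step 2: The differential.} There are finitely many trajectories of index one ending at $x$, up to translation. So near $x$ the zero set of $\pi^1$ in $W^0\cup W^1$ is a star, consisting of the point $x$ and one ray $\{v_\rho:\rho>\rho_0\}$ for each such trajectory. The connecting map $H^0(\{x\})\to H^1_c(\text{rays})$ sends $1$ to the sum of the rays, each oriented by $\rho$, up to one overall sign. Base change along $\{0\}\subset\cE_y$ and open inclusions respect the cofiber sequences of Lemma \ref{lem:formal}(a). By the discussion after Lemma \ref{lem:thom}, they send $1$ to the generator of $o_\bx$. They send the ray of $v$ to the image of that generator under \eqref{eq:glue}, with $D_v$ oriented by $\partial_sv$. This proves (a).

For a trivialization, each $\mathrm{gr}^j$ is a wedge of spheres of dimension $-j$. So (a) and Proposition \ref{prop:single} give the first claim in (b).

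\emph{Step 3: Continuation maps.} Choose a regular continuation datum $\fd_s$ with nonincreasing slope, equal to $\fd'$ for $s\leq0$ and to $\fd$ for $s\geq1$. Here $\fd'$ is regular of slope $\tau'$. The paths $s\mapsto\fd_{s+\rho}$, with a fixed large $R$, give a map $[0,\infty]_\rho\to\cP^{\tau'}$ which joins $\fd'$ to $\fd$. The map in question is therefore
\[X(\{\infty\})\longrightarrow X([0,\infty])\xleftarrow{\ \simeq\ }X([0,\infty))\xleftarrow{\ \simeq\ }X(\{0\}).\]
By regularity, the index again defines filtrations by closed sets, and these maps respect them. The middle map is an equivalence on each quotient by Lemma \ref{lem:formal}(c). So is the right map, because translation acts on each $[0,T]$ and the proof of Lemma \ref{lem:strata} applies. It remains to compute the induced map $CF^j(\fd)\to CF^j(\fd')$.

Carry out Step 1 near the point $(\infty,x)$ of this family. To compare $\pi^0$ with $\pi^1$ over $[0,\infty]$, we first delete $\rho=\infty$ by Lemma \ref{lem:formal}(c). For large $\rho_0$, the index zero part of the zero set of $\pi^1$ over $I=[\rho_0,\infty]$ is a compact star $S$. It consists of $(\infty,x)$ and one arc $\{(\rho,v_\rho)\}$ for each index zero continuation solution $v$ ending at $x$. The proper map $S\to I$ gives a map $\Gamma(I/I)\to\Gamma(S/I)$ which commutes with base change. The two endpoints define the same class in $H_0\Gamma(I/I)=H_0(I)$. Hence the class of $x$ over $\infty$ equals the sum of the classes of the $v_{\rho_0}$ over $\rho_0$. By Step 1, this sum is the image of the generator of $o_\bx$ under the continuation map.
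\end{proof}

\subsection{Constructing the cyclotomic structure}

An \emph{orthogonal cyclotomic spectrum} is an orthogonal $S^1$-spectrum $X$ with maps $\Phi^{C_k}X\to X$ which are equivalences on the fixed points of all finite subgroups, and which are compatible with the natural maps $\Phi^{C_l}\Phi^{C_k}X\to\Phi^{C_{kl}}X$. Such objects map functorially to genuine cyclotomic spectra \cite[Section II.3]{NS}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) The covers \eqref{eq:cover} and $u\mapsto u(ks,kt)$, together with the cyclotomic structure of the boundary system, identify $W\to B$ with $W^{C_k}\to B^{C_k}$. Indeed, $\ell$ and the distance condition are defined pointwise. These identifications are equivariant for $S^1\cong S^1/C_k$, and are multiplicative in $k$. Composing with \eqref{eq:r} gives strictly compatible maps $\Phi^{C_k}X(\cP)\to X(\cP)$, which restrict to maps $\Phi^{C_k}X(\cP^\tau)\to X(\cP^{\tau/k})$. All of them are genuine equivalences by Proposition \ref{prop:fixed}.

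(b) The statements on homology follow from Proposition \ref{prop:compare}. For finiteness, choose a nondegenerate $C_k$-invariant datum $\fd$ of slope $\tau$, namely the $k$-fold cover of a generic datum of slope $\tau/k$. The intermediate covers are then nondegenerate as well. By Propositions \ref{prop:fixed} and \ref{prop:single}, $X(\{\fd\})\to CF^\tau$ is a genuine $C_k$-equivalence.

Filter $X(\{\fd\})$ by action, one $C_k$-orbit of periodic orbits at a time. If $x$ has stabilizer $K$, the corresponding quotient is induced from the $K$-spectrum $\Gamma(W_{\{\fd\}}(x)/B_{\{\fd\}})$, as one checks on geometric fixed points. Choose $y\in Y^K$ over $x$. Let $V_0$ and $V_1$ be the kernel and cokernel of $d\pi$ at the constant solution. Restrict to the fiber over $y$, and then to an equivariant chart $\pi(q,v)=(q,\psi(q,v))$ as in Lemma \ref{lem:thom}. Deform $\psi$ to zero, and set $q=0$. On the geometric fixed points of any subgroup, each step is a map of Thom spectra over weakly contractible spaces, by Lemma \ref{lem:strata}(c) and the cyclotomic structure. So each step is a $K$-equivalence, and we arrive at
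\[\Gamma(V_0\times0/V_1)\simeq\Sigma^{V_1}\Gamma(V_0/\mathrm{pt}).\]
Evaluation of functions gives a $K$-map $\Gamma(V_0/\mathrm{pt})\to F(S^{V_0},\bS)$. It commutes with restriction to fixed points, so it is an equivalence by Proposition \ref{prop:fixed} and the proof of Proposition \ref{prop:formula}. Thus $CF^\tau$ is built from finitely many cells $C_{k+}\wedge_KS^{V_1-V_0}$.

(c) A map of orthogonal cyclotomic spectra which is an underlying equivalence is an equivalence of genuine cyclotomic spectra. Narrowing the collar, or decreasing the norm used in \eqref{eq:R}, enlarges $\cP$. The inclusion induces an equivalence, since Proposition \ref{prop:single} applies to both spaces.

Any two choices of $\epsilon$, $\ell$ and the distance function are joined by a one-parameter family. Such a family, or a homotopy of cyclotomic trivializations, gives a map $W\to B$ over $[0,1]$ to which all of our arguments apply, with parameter space $Y\times[0,1]$. Each endpoint gives a zigzag of orthogonal cyclotomic spectra
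\[\Gamma(W_i/B_i)\longleftarrow\Gamma(W/B)|_{B_i}\longrightarrow\Gamma(W/B).\]
These maps are underlying equivalences, by Propositions \ref{prop:formula} and \ref{prop:single} and Lemmas \ref{lem:thom} and \ref{lem:strata}.
\end{proof}

\begin{remark}
If the trivialization is compatible only with covers of degree a power of $p$, the same proof gives a genuine $S^1$-spectrum with the equivalences of part (a) for those degrees.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
We use Example \ref{ex:pol}. By Proposition \ref{prop:fixed} we must compute $\Gamma(W^{S^1}/B^{S^1})$. Let
\[U=\{(\fp,q,q',e)\in\cP^{S^1}\times M^\circ\times M^\circ\times\R^{n+m}:\operatorname{dist}(q,q')<\epsilon\}.\]
The formula for $\pi$, with $\gamma=q$ and $u(0)=q'$, makes $U$ a Fredholm family over $M^\circ\times\cP^{S^1}$. The projection $q':U\to M$ is a weak equivalence, and the index bundle is $TM+\R^{n+m}-\Lambda$.

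An $S^1$-invariant half-cylinder solves $\partial_su=-\nabla H_s$. It is determined by $u(0)$, and its energy is finite as long as it stays in $M$. So $W^{S^1}$ is the closed subset of $U$ on which the backward trajectory of $q'$ never reaches $\partial M$. On the collar, backward trajectories cross the levels of $r$ transversely and leave $M$ in finite time. Forget the contractible choices $q$ and $e$. Translating until the trajectory reaches the outer half of the collar then retracts $U\setminus W^{S^1}$ onto the product of $\cP^{S^1}$ with that half. Thus $(U,U\setminus W^{S^1})\simeq(M,\partial M)$. Lemmas \ref{lem:formal}(a) and \ref{lem:thom} give
\[\Phi^{S^1}SH^\bullet(M,\bS)\simeq(M/\partial M)^{\Lambda-\R^{n+m}-TM},\]
and Atiyah duality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mup}]
We use Example \ref{ex:gr}. Let $\gamma^{(p)}$ be the $p$-fold cover of $\gamma$. Every section along $\gamma^{(p)}$ can be written uniquely as
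\[\sum_{j=0}^{p-1}e^{2\pi jtJ_0}\,\xi_j(pt),\]
where the $\xi_j$ are sections along $\gamma$. Given $(\gamma,P)\in Y_U$, let $P^{(p)}$ be the projection which applies $P$ to each $\xi_j$. This operation preserves smoothing operators and takes $\Pi_{J_0}$ to $\Pi_{J_0}$, so it defines a map $Y_U\to Y_U^{C_p}$. Rotation multiplies the factors $e^{2\pi jtJ_0}$ by complex scalars, and these commute with $P$. So the map is equivariant for $S^1\cong S^1/C_p$.

On $C_p$-invariant sections, $P^{(p)}$ is $P$. Hence the base change of $W^{C_p}\to B^{C_p}$ along this map is $W\to B$. We obtain equivariant maps
\[\Gamma(W/B)\longrightarrow\Gamma(W^{C_p}/B^{C_p})\simeq\Phi^{C_p}\Gamma(W/B)\longrightarrow\Gamma(W/B)^{tC_p},\]
which form a cyclotomic structure.

By Proposition \ref{prop:single} and Lemmas \ref{lem:thom} and \ref{lem:strata}, $CF^\tau_{MUP}$ has a finite filtration whose quotients are Thom spectra over the spaces $(Y_U)_x\simeq\Z\times BU$. On compact subsets, the spherical fibration is that of minus the universal bundle, up to a constant shift with the parity of $|x|$. These restrictions determine the fibration, because the homotopy groups of $BGL_1(\bS)$ are finite. So the quotient for $x$ is $\Sigma^{-|x|}MUP$, and its component of index $j$ is $\Sigma^{-j}MU$. The second filtration is the filtration by index, and Proposition \ref{prop:compare}(a) identifies its connecting maps.
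\end{proof}

\subsection{Frobenius lifts}

\begin{proof}[Proof of Theorem \ref{thm:frob}]
Give $\partial M$ its standard contact form, whose Reeb flow is the free action of the scalars on the link, normalized to have period $1$. The manifold $M$ is homotopy equivalent to a wedge of $3$-spheres, so $LM$ is simply connected. Every trivialization therefore gives the standard signs and, after a shift, the standard grading.

The scalars act on the holomorphic volume form with weight $4-8$, so a simple Reeb orbit has Maslov index $-8$. The Morse--Bott spectral sequence of \cite[(3.2)]{Sei}, see also \cite{KvK}, gives for $\tau\notin\Z$
\begin{equation}\label{eq:fermat}
HF^*(\tau;\F_p)\cong H^*(M;\F_p)\oplus\bigoplus_{1\leq i<\tau}H^{*-8i}(\partial M;\F_p),
\end{equation}
and the continuation maps are the inclusions. There are no differentials, because the summands lie in degrees $[0,3]$ and $[8i,8i+5]$.

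Write $X=SH^\bullet(M,\bS)$ and $\Phi=\Phi^{C_p}$, and take homology with coefficients in $\F_p$. The connecting map of the cofiber sequence $X_{hC_p}\to X^{C_p}\to\Phi X$ is the composite $\Phi X\to X^{tC_p}\to\Sigma X_{hC_p}$. Suppose that a Frobenius lift exists, possibly after $p$-completion. Then this composite vanishes on homology, so $H_*(X^{C_p})\to H_*(\Phi X)$ is onto.

By \eqref{eq:fermat} there is a nonzero class $z\in H_{-8}(\Phi X)$. Lift it to a class $\tilde z\in H_{-8}((CF^\tau)^{C_p})$ for some large $\tau\notin\Z$, and let $z_\tau\in H_{-8}(\Phi CF^\tau)$ be the image of $\tilde z$. The cofiber of $CF^{3/2}\to CF^\tau$ has homology only in degrees at most $-16$. Homotopy fixed points preserve upper bounds on homotopy groups. So the image of $\tilde z$ in $\pi_{-8}(CF^\tau\wedge H\F_p)^{hC_p}$ comes from $CF^{3/2}$, and so does its image in the Tate construction.

For a finite genuine $C_p$-spectrum $A$, the natural map
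\[H_*(\Phi A)\otimes\hat H^{-*}(C_p;\F_p)\longrightarrow\pi_*(A\wedge H\F_p)^{tC_p}\]
is an isomorphism, as one checks on $\bS$ and $\Sigma^\infty_+C_p$. By Theorem \ref{thm:main}(b) this applies to $CF^{3/2}$ and $CF^\tau$. Hence $z_\tau\otimes1$ comes from $H_*(\Phi CF^{3/2})\otimes\hat H^{-*}(C_p;\F_p)$, and so $z_\tau$ comes from
\[H_{-8}(\Phi CF^{3/2})\cong HF^8\big(\tfrac{3}{2p};\F_p\big)\cong H^8(M;\F_p)=0.\]
This contradicts $z\neq0$.
\end{proof}

\begin{remark}\label{rk:model}
One may replace $3/2$ by any nonintegral $\tau_0>1$, and the degree $-8$ by $-8\lfloor\tau_0\rfloor$, since $\tau_0/p<\lfloor\tau_0\rfloor$. The argument thus needs only a presentation of $X$ as a colimit of finite genuine $C_p$-spectra lifting Floer cohomology, on which geometric fixed points divide the slope by $p$. The spectrum of \cite{Rez} is constructed with such a presentation.
\end{remark}

\end{document}
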